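\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}_2}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Parity Fixing: Optimal Listing and Encoding of Unlabeled Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with two classical tasks concerning the $g_n$ isomorphism
classes of graphs on $n$ vertices: to list one graph from each class, and to
store a class in as few bits as possible. We give a deterministic listing
algorithm that needs constant time per graph and polynomial space. We also
give a polynomial time encoding that, for large $n$, uses at most
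$(1+2^{-n/3})g_n$ code words. Its length is exactly
$\lceil\log_2 g_n\rceil$ for almost all $n$. The best earlier guarantees
known to us are polynomial delay (Goldberg, 1992) and a surplus of $O(n)$
bits (Naor, 1990).

As in orbitopal fixing,
representatives are selected by sorting the columns of a matrix
lexicographically, but the entries of this matrix are parities of edge
variables. Fixing a few of its rows then leaves affine spaces that consist of
representatives only.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A graph on $n$ vertices can be written down in up to $n!$ ways. A program
that runs through all graphs should meet only one of these copies, and a
program that stores a graph should not spend bits on saying which copy it
holds. This paper shows that both aims can be reached at essentially the
least possible cost, without a polynomial time isomorphism test.

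Let $g_n$ be the number of isomorphism classes of simple graphs on
$[n]=\{1,\dots,n\}$. All logarithms are binary. We have
\begin{equation}\label{eq:M}
  g_n\ \ge\ M_n:=\frac{2^N}{n!},\qquad\text{where } N:=\binom n2 .
\end{equation}

The \emph{listing problem} asks for exactly one graph from every class. The
usual goal for such a problem is \emph{constant amortized time}: the current
object is kept in an array, and the total work is proportional to the number
of objects. This has long been achieved for set partitions~\cite{Ehr}, free
trees~\cite{WROM}, and necklaces~\cite{RSW}. For graphs, the standard methods
are orderly generation~\cite{Read} and canonical augmentation~\cite{McK}.
The best proven bound is due to Goldberg~\cite{Gol}, who obtained polynomial
delay in polynomial space. To our knowledge it has remained open whether
constant amortized time is possible.

The \emph{encoding problem} goes back to Tur\'an~\cite{Tur}. It asks for
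polynomial time algorithms that turn a graph into a short binary word, and
the word back into an isomorphic graph. At least $\lceil\log g_n\rceil$ bits
are necessary. Naor~\cite{Naor} achieved $N-n\log n+O(n)$ bits, which leaves
a gap of order~$n$.

Our use of sorted columns follows the orbitopal fixing method of Kaibel, Peinhardt, and
Pfetsch~\cite{KPP} for 0/1-matrices whose columns may be permuted. They take
the matrices with lexicographically sorted columns as representatives.
Instead of testing this condition by means of inequalities, they work out
which variables it forces at a node of the search tree, also relative to an
affine subspace. One of their constructions shows, by a binary tree, how
logarithmically many sorted rows tell the columns apart.

For graphs, sorting the columns of the adjacency matrix does not suffice,
because a permutation of the vertices moves the rows as well. We therefore
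sort a different matrix. Each of its rows records which vertices have an odd
number of neighbors in a certain set, and this set is determined by the
earlier rows. The rows of this matrix do not move when vertices are renamed.
Moreover, prescribing them imposes \emph{linear} equations over $\F$ on the
edge variables, so that the consequences can be determined exactly. We call
this \emph{parity fixing}. The results are as follows.
\begin{itemize}
\item[$\circ$] All but an exponentially small fraction of the classes have
  representatives that fill a disjoint union of large affine spaces. Each of
  these spaces has a basis of triangles and $4$-cycles
  (Proposition~\ref{prop:batch} and Theorem~\ref{thm:code}).
\item[$\circ$] For large $n$, unlabeled graphs can be encoded and decoded in
  polynomial time with at most $(1+2^{-n/3})g_n$ code words
  (Theorem~\ref{thm:code}). The length exceeds the optimum by at most one
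  bit, and it is optimal for all but $O(\log^2x)$ values $n\le x$
  (Corollary~\ref{cor:length}).
\item[$\circ$] Unlabeled graphs can be listed in constant amortized time and
  polynomial space. After polynomial preprocessing, even the worst-case delay
  can be made constant (Theorem~\ref{thm:list}).
\end{itemize}

All algorithms are deterministic. Running times refer to a random access
machine with words of $O(\log n)$ bits. Apart from elementary facts, the only
result we use is that the binary reflected Gray code can be generated with
constant time per step~\cite{BER}. Several ingredients have forerunners,
which are credited in Sect.~\ref{sec:compare}.

\section{Sorted Graphs}\label{sec:sorted}

We identify a subset of $[n]$ with its incidence vector in $\F^n$, and a
graph with its adjacency matrix $A$ over $\F$. Thus $AQ$ is the set of
vertices with an odd number of neighbors in $Q$. The following procedure
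maintains an ordered partition of $[n]$, whose parts we call \emph{cells},
and a list of sets $Q_1,\dots,Q_m$.

\medskip
\noindent\textbf{Algorithm 1} (Parity refinement).
\begin{enumerate}
\item Start with the single cell $[n]$. Set $Q_1\leftarrow[n]$ and
  $m\leftarrow1$.
\item For $j=1,2,\dots$, as long as $j\le m$, perform \emph{step $j$}:
  \begin{enumerate}
  \item Set $a_j\leftarrow AQ_j$.
  \item Go from left to right through the cells $D$ present at the beginning
    of the step. If $D\cap a_j$ and $D\setminus a_j$ are both nonempty,
    replace $D$ by these two sets, in this order, increase $m$ by one, and
    set $Q_m\leftarrow D\cap a_j$.
  \end{enumerate}
\end{enumerate}
\medskip

The number of cells always equals $m$. The cells that are present at the
moment when $m=j$ are called the \emph{blocks of step $j$}. At the beginning
of step~$j$, each of these $j$ blocks is a union of consecutive cells. The
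blocks of step $j+1$ arise from those of step $j$ by splitting one of them.

\begin{remark}\label{rem:span}
By induction, $Q_1,\dots,Q_j$ is a basis of the space spanned by the blocks of
step~$j$. Hence, for each such block $C$, the vector $AC$ is constant on every
cell present after step~$j$. If the algorithm ends with $r$ cells, then it
performs exactly $r$ steps, and the final cells are the blocks of step~$r$.
\end{remark}

We call a graph \emph{separable} if the algorithm ends with $n$ cells, and
\emph{sorted} if these cells are $\{1\},\dots,\{n\}$, in this order. So a
graph is sorted if and only if the matrix with rows $a_1,a_2,\dots$ has
strictly decreasing columns in the lexicographic order. Since Algorithm~1
commutes with renaming the vertices, we have the following.

\begin{remark}\label{rem:canon}
Every separable graph is isomorphic to exactly one sorted graph. This graph,
and an isomorphism to it, can be computed in polynomial time.
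\end{remark}

From now on we assume $n\ge n_0$, where $n_0$ is an absolute constant large
enough for the estimates below. Smaller graphs are handled by finite tables.
Let
\[
  L:=\lceil 40\log n\rceil .
\]
The \emph{defect} of a partition of $[n]$ is $n$ minus its number of cells.
If the defect is $d$, then at most $2d$ vertices lie in cells that are not
singletons. A graph is \emph{ordinary} if it is separable and the defect after
step $L$ is at most $n/20$. Otherwise it is \emph{exceptional}. These
properties are invariant under isomorphism and can be checked in polynomial
time.

\section{The Geometry of Fixing Parities}\label{sec:geometry}

We now run Algorithm~1 without a graph and choose the vectors $a_j$
ourselves. Suppose that $a_1,\dots,a_{j-1}$ have been chosen, that
$AQ_i=a_i$ ($i<j$) holds for at least one graph~$A$, and that the algorithm
has not stopped. We call $a\in\F^n$ \emph{admissible} in step $j$ if one of
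these graphs also satisfies $AQ_j=a$.

\subsection{The Tree of Sorted Runs}

\begin{lemma}\label{lem:admissible}
There is one bit for each block $C$ of step $j$ such that $a$ is admissible if
and only if, for every $C$, the parity of $|a\cap C|$ equals this bit. The
bits can be computed in polynomial time from $a_1,\dots,a_{j-1}$.
\end{lemma}

\begin{proof}
Graphs are the same as alternating bilinear forms on $\F^n$. Extend
$Q_1,\dots,Q_j$ to a basis $b_1,\dots,b_n$. A form is then given by the values
$b_i^TAb_k$ for $i<k$, and these can be chosen freely. The equations
$AQ_i=a_i$ ($i<j$) prescribe exactly the values with $i<j$. Therefore $a$ is
admissible if and only if
\[
  Q_i^Ta=a_i^TQ_j\quad\text{for all } i<j,\qquad\text{and}\qquad Q_j^Ta=0 .
\]
By Remark~\ref{rem:span}, prescribing $Q_1^Ta,\dots,Q_j^Ta$ is equivalent to
prescribing $C^Ta$ for all blocks $C$.
\end{proof}

In a \emph{sorted run} we choose every $a_j$ to be admissible and to meet each
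cell in an initial segment, possibly empty or full. All cells are then
intervals, and $a_j$ is given by the numbers $k=|a_j\cap D|$. We choose these
numbers one cell at a time, from left to right. This arranges the sorted runs
in a rooted tree of depth at most $n^2$, in which every node has at most $n+1$
children.

We put weights on the edges of this tree. Let the current cell have size $s$.
\begin{itemize}
\item[$\circ$] If it is not the last cell of its block, then every
  $k\in\{0,\dots,s\}$ is allowed, with weight $\binom sk2^{-s}$.
\item[$\circ$] If it is the last cell of its block, then
  Lemma~\ref{lem:admissible} fixes the parity of $k$. Every $k$ of this parity
  is allowed, with weight $\binom sk2^{-(s-1)}$.
\end{itemize}
In both cases the weights at the node add up to one.

A leaf is \emph{complete} if its run ends with $n$ cells. In this case
$Q_1,\dots,Q_n$ is a basis of $\F^n$, so exactly one graph satisfies
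$AQ_j=a_j$ for all $j$. This is a bijection between the complete leaves and
the sorted graphs.

\begin{proposition}\label{prop:index}
There is an injective map from the sorted graphs to
$\{0,\dots,\lceil M_n\rceil-1\}$ that can be computed and inverted in
polynomial time.
\end{proposition}

\begin{proof}
Consider the product of the weights on the path to a complete leaf. The
binomial coefficients belong to successive splittings of $[n]$ into
singletons, so their product is $n!$. Step $j$ has $j$ blocks and thus
contributes the factor $2^{-(n-j)}$. The product is therefore
\[
  n!\prod_{j=1}^n2^{-(n-j)}=\frac1{M_n}.
\]

Assign the interval $[0,M_n)$ to the root. Divide the interval of each node
into consecutive half-open intervals for its children, in proportion to the
weights. Every complete leaf receives a half-open interval of length exactly
one. We map its graph to the unique integer in this interval.

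To compute the map, follow the path given by Algorithm~1. To invert it,
descend along the intervals that contain the given integer, and solve the
equations $AQ_j=a_j$ at the leaf. All endpoints are integer multiples of
$M_n2^{-n^2}$, so exact arithmetic takes polynomial time.
\end{proof}

\subsection{Affine Spaces of Representatives}

Let $A$ be sorted and ordinary, and let $Y$ be the set of vertices that form
singleton cells after step $L$. Then $|Y|\ge0.9\,n$. In each block of step $L$
that meets $Y$, we call the smallest vertex of $Y$ the \emph{root}. Let
$F=F(A)$ consist of the vertices of $Y$ that are not roots. Thus
\begin{equation}\label{eq:F}
  |F|\ \ge\ 0.9\,n-L\ \ge\ 0.85\,n .
\end{equation}
For $u\in F$, let $\rho(u)$ be the root of its block, and put
$w_u:=\{u,\rho(u)\}\in\F^n$. For distinct $u,v\in F$ we define the
\emph{switch}
\[
  S_{uv}:=w_uw_v^T+w_vw_u^T .
\]
This graph is a triangle if $\rho(u)=\rho(v)$, and a $4$-cycle otherwise. All
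its edges lie inside $Y$, and $\{u,v\}$ is its only edge inside $F$. The
\emph{batch} of $A$ is the affine space of all graphs that arise from $A$ by
adding switches.

\begin{proposition}\label{prop:batch}
Every graph in the batch of $A$ is sorted and ordinary, and has the same $F$
and $\rho$ as~$A$. Hence the sorted ordinary graphs are partitioned into
batches. Each batch has at least $2^{0.35n^2}$ members, and exactly one of
them has no edge inside~$F$.
\end{proposition}

\begin{proof}
For $j\le L$, the vector $Q_j$ is constant on the blocks of step $L$. Thus
$w_u^TQ_j=0$ for all $u\in F$, and so $S_{uv}Q_j=0$. By induction, the first
$L$ steps of Algorithm~1 are the same for $A$ and for $A+S_{uv}$.

In a later step, adding $S_{uv}$ changes $a_j$ only in coordinates that belong
to~$Y$. These vertices already form singleton cells. So the same cells are
split in the same way, and the same sets are appended to the list. This proves
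the first claim.

Since $\{u,v\}$ is the only edge of $S_{uv}$ inside $F$, every graph on $F$ is
induced by exactly one member of the batch. Finally, \eqref{eq:F} gives
$\binom{|F|}2\ge0.35\,n^2$.
\end{proof}

Within a batch, then, the edge variables inside $F$ are free, they fix all
other variables, and every choice yields a representative. We call the member
without edges inside $F$ the \emph{seed} of the batch.

\begin{lemma}\label{lem:first}
One seed can be computed in polynomial time.
\end{lemma}

\begin{proof}
We construct a sorted run. In each step, first choose $k=\lfloor s/2\rfloor$
for every cell of size~$s$. Then, in every block whose parity is wrong,
increase $k$ by one in a single cell. If possible, use a cell whose size is
not~$2$ for this. The result is admissible by Lemma~\ref{lem:admissible}.
Every cell of size $s\ge3$ is split into two parts with sizes between $s/4$
and $3s/4$.

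Let $h:=\lceil\log L\rceil$. Up to the end of step $h$, all cells have size at
least $n/4^h\ge3$. So their number doubles in each of these steps and reaches
$2^h\ge L$. Consequently the run has at least $L$ steps, and every block of a
step $j\le L$ has at least three vertices.

Suppose that a cell of size $2$ is not split in a step $j<L$. Then all cells
of its block have size $2$, and all the others are split into singletons. Its
block in step $j+1$ therefore contains a singleton, and the cell is split in
that step. It follows that all cells are singletons after
$\lceil\log n/\log(4/3)\rceil+2\le L$ steps.

The run thus ends in a complete leaf whose graph is ordinary. Adding the
switches of its edges inside $F$ yields a seed.
\end{proof}

\section{Encoding Unlabeled Graphs}\label{sec:code}

Proposition~\ref{prop:index} takes care of the ordinary graphs. In an
exceptional graph, we show that the edges at a few vertices are highly
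redundant. For $1\le r\le L$ let $\beta_r:=\lfloor rn-n/2\rfloor$.

\begin{lemma}\label{lem:exceptional}
Given an exceptional graph $A$, one can find in polynomial time a set $X$ of
$r$ vertices, with $1\le r\le L$, that has the following property. For every
numbering of the other vertices, which turns $A-X$ into a graph $A'$ on
$[n-r]$, one can compute a binary word of length $\beta_r$ from which, given
$r$ and $A'$, a copy of $A$ can be rebuilt. Both computations take polynomial
time.
\end{lemma}

\begin{proof}
There are three cases. Two bits of the word say which one applies, and
shorter words are padded.

\smallskip\noindent
\emph{Case 1:} Algorithm~1 stops after $r<L$ steps. Let $X$ contain one vertex
$x_C$ from each block $C$ of step~$r$. For $v\notin X$ we have, in $\F$,
\begin{equation}\label{eq:recover}
  A_{v,x_C}\ =\ (AC)_v+\sum_{u\in C\setminus\{x_C\}}A_{v,u}.
\end{equation}
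The sum involves only edges of $A-X$. By Remark~\ref{rem:span}, the final
cells are the blocks, and $AC$ is constant on each of them. So it suffices to
record the block of every vertex, the value of every $AC$ on every block, and
the edges inside~$X$. As $\log r\le r-1$, this takes at most
\[
  n\log r+2L^2+3\ \le\ rn-n+2L^2+3\ \le\ \beta_r
\]
bits.

\smallskip\noindent
\emph{Case 2:} There are at least $L$ steps, and the defect after step $L$
exceeds $n/20$. Let $r=L$, and choose $X$ from the blocks of step $L$ as in
Case~1. Then \eqref{eq:recover} holds again. Now each $AC$ is constant on the
cells present after step~$L$, and there are fewer than $0.95\,n$ of these. We
record the block and the cell of every vertex, the value of every $AC$ on
every cell, and the edges inside~$X$. Since $0.05\,L\ge2\log n$, this takes at
most
\[
  n\log L+n\log n+0.95\,Ln+L^2+4\ \le\ Ln-\tfrac12n\log n\ \le\ \beta_L
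\]
bits.

\smallskip\noindent
\emph{Case 3:} There are at least $L$ steps, the defect after step $L$ is at
most $n/20$, and $A$ is not separable. Let $u\ne v$ lie in a common final
cell. By Remark~\ref{rem:span}, they have the same adjacency to every vertex
that forms a final singleton cell. There are at most $n/10$ other vertices.
Let $X=\{v\}$. We record $u$ and the symmetric difference between the
neighborhood of $v$ in $A$ and that of $u$ in $A-X$. This is a set of at most
$n/10$ vertices, which we give by its rank among all such sets. There are at
most $2^{H(0.1)n}\le2^{0.47n}$ of them, where $H$ is the binary entropy
function. So $0.47\,n+\log n+4\le\beta_1$ bits suffice.
\end{proof}

\begin{theorem}\label{thm:code}
There are integers $c_n$ and polynomial time algorithms $\enc$ and $\dec$ such
that, for every graph $A$ on $[n]$, we have $\enc(A)\in\{0,\dots,c_n-1\}$, and
$\dec(n,\enc(A))$ is isomorphic to $A$. For all large $n$,
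\[
  c_n\ \le\ (1+2^{-n/3})M_n\ \le\ (1+2^{-n/3})\,g_n ,
\]
and the values of $\enc$ on exceptional graphs lie in the range
$\{\lceil M_n\rceil,\dots,c_n-1\}$, which has at most $2^{-n/3}M_n$ elements.
\end{theorem}

\begin{proof}
We proceed recursively. The encoder also returns an isomorphism from its input
to the decoded graph. For $n<n_0$ we use a table with $c_n=g_n$. For
$n\ge n_0$ we set
\[
  c_n:=\lceil M_n\rceil+\sum_{r=1}^L2^{\beta_r}c_{n-r}.
\]

An ordinary graph is sorted by Remark~\ref{rem:canon} and then receives its
number from Proposition~\ref{prop:index}. For an exceptional graph, we find
$X$ by Lemma~\ref{lem:exceptional} and encode $A-X$ recursively. The returned
isomorphism numbers the vertices of $A-X$ as the decoder will see them. We
compute the word of Lemma~\ref{lem:exceptional} for this numbering. The pair
consisting of this word and the code of $A-X$ is stored in the range that
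belongs to the $r$-th summand. The decoder reverses these steps; on a number
for which this fails, it returns the empty graph. Each algorithm makes at most
one recursive call, so both run in polynomial time.

It remains to estimate $c_n$. For $1\le r\le L$ we have
\[
  \frac{M_{n-r}}{M_n}=2^{-rn+r(r+1)/2}\,\frac{n!}{(n-r)!}\ \le\ 2^{-rn+L^2}n^L .
\]
Hence, for $n\ge n_0$,
\[
  \sum_{r=1}^L2^{\beta_r}M_{n-r}\ \le\ L\,2^{-n/2+L^2}n^L\,M_n\ \le\ 2^{-0.4n}M_n .
\]
Choose $K\ge4$ such that $c_n\le KM_n$ for all $n<n_0$. By induction, we get
for $n\ge n_0$
\[
  c_n\ \le\ \lceil M_n\rceil+K2^{-0.4n}M_n\ \le\ KM_n .
\]
The first of these two inequalities, together with~\eqref{eq:M}, yields the
claims for large~$n$.
\end{proof}

\begin{corollary}\label{cor:length}
For all large $n$, the code length $\lceil\log c_n\rceil$ is at most
$\lceil\log g_n\rceil+1$. It equals $\lceil\log g_n\rceil$ for all but
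$O(\log^2x)$ values $n\le x$.
\end{corollary}

\begin{proof}
The first claim is immediate. Put $\delta_n:=2^{1-n/3}$, so that
$\log c_n<\log M_n+\delta_n$ for large~$n$. Call a large $n$ \emph{critical}
if $\lceil\log c_n\rceil>\lceil\log g_n\rceil$. Then the interval
$[\log M_n,\log M_n+\delta_n)$ contains an integer. This means that the
fractional part of $\log n!$ is less than $\delta_n$.

Let $n$ and $n'$ be critical with $n+2\le n'\le2n$, and let $P:=n'!/n!$. Then
$\log P$ is at distance less than $\delta_n$ from an integer. The integer $P$
has an odd factor greater than one, so this distance is at least $1/P$. Thus
\[
  (2n)^{n'-n}\ \ge\ P\ >\ 2^{n/3-1},
\]
and $n'-n=\Omega(n/\log n)$. Every interval $[y,2y]$ therefore contains
$O(\log y)$ critical values.
\end{proof}

\section{An Algorithm for Listing Unlabeled Graphs}\label{sec:list}

The encoder may give different numbers to isomorphic exceptional graphs. For
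listing, these duplicates have to be removed. Exceptional graphs are so rare
that slow methods suffice.

\begin{lemma}\label{lem:slow}
For large $n$, exactly one graph from every exceptional class can be listed in
total time $2^{-n/4}M_n$ and in polynomial space.
\end{lemma}

\begin{proof}
Let $\ell:=\lceil n^{2/3}\rceil$. For a tuple $T$ of $\ell$ distinct vertices,
group the other $n-\ell$ vertices by their adjacency vectors to~$T$. Call $T$
\emph{sharp} if there are more than $n-2\ell$ groups. Call a graph
\emph{tame} if it has a sharp tuple. This property is invariant under
isomorphism, and it can be tested in time $n^\ell\poly(n)$. We treat the two
kinds of graphs one after the other.

\smallskip\noindent
\emph{Tame graphs.} Consider all orderings of the vertices that start with a
sharp tuple and continue with the other vertices in lexicographic order of
their adjacency vectors, ties being broken in all possible ways. If the groups
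of a sharp tuple have sizes $s_1,s_2,\dots$, then
$\prod_is_i!\le n^{\sum_i(s_i-1)}\le n^\ell$. So there are at most $n^{2\ell}$
orderings. Let $\can(A)$ be the lexicographically largest adjacency matrix
that they produce. It is isomorphic to $A$, depends only on the class of $A$,
and can be computed in time $2^{o(n)}$ and polynomial space.

For each $i\in\{\lceil M_n\rceil,\dots,c_n-1\}$ we compute $A=\dec(n,i)$. We
output $A$ if it is exceptional and tame, and if $\enc(\can(A))=i$. By
Theorem~\ref{thm:code}, every tame exceptional class is output exactly once.
The time needed is $2^{-n/3+o(n)}M_n$.

\smallskip\noindent
\emph{Other graphs.} If $A$ is not tame, then $(1,\dots,\ell)$ is not sharp.
So at least $\ell$ of the vertices $\ell+1,\dots,n$ repeat the adjacency vector
of a smaller one among these vertices. By choosing $\ell$ such vertices and
their partners, we see that at most $n^{2\ell}2^{N-\ell^2}$ graphs have this
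property.

We enumerate these graphs as follows. Run through the at most $2^{\ell n}$
choices for the edges between $[\ell]$ and the other vertices. For each choice
for which $(1,\dots,\ell)$ is not sharp, run through all choices for the
remaining edges. Output the resulting graph if it is exceptional, is not tame,
and has the lexicographically largest adjacency matrix in its class. The last
condition is checked by trying all permutations. The time needed is at most
\[
  \bigl(2^{\ell n}+n^{2\ell}\,2^{N-\ell^2}\,n!\bigr)\poly(n)\ \le\ 2^{-n}M_n ,
\]
because $\ell^2\ge n^{4/3}$. The space is again polynomial.
\end{proof}

The listing algorithm consists of one foreground process and two background
processes. Each of them works in its own part of the memory.

\medskip
\noindent\textbf{Algorithm 2} (Listing).
\begin{enumerate}
\item \emph{Preprocessing.} Compute a seed $A_0$ by Lemma~\ref{lem:first}, and
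  make it the current seed.
\item \emph{Foreground.} Starting at the current seed, run through its batch
  in Gray code order with respect to the switches, and output every member.
  Then take over the next seed from the seed search. Stop if there is none.
\item \emph{Seed search.} Run through all pairs $(F',A)$, where
  $F'\subseteq[n]$ has at least $0.85\,n$ elements and $A$ is a graph without
  edges inside $F'$. Whenever $A$ is sorted and ordinary, $F(A)=F'$, and
  $A\ne A_0$, prepare $A$ as the next seed and wait until it is taken over.
\item \emph{Exceptional graphs.} Run the algorithm of Lemma~\ref{lem:slow},
  and pass on its outputs.
\end{enumerate}
After each output of the foreground, each of the two background processes
executes one machine instruction, unless it is waiting or has finished.
Preparing a seed means writing it into a spare array, building the table of
its switches, and initializing the Gray code.
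\medskip

\begin{theorem}\label{thm:list}
Exactly one graph from every isomorphism class of graphs on $[n]$ can be
listed deterministically in polynomial space, with either of the following
guarantees.
\begin{enumerate}
\item Every graph is presented as an adjacency matrix in one of three arrays.
  After polynomial preprocessing, the time between consecutive outputs is
  $O(1)$ in the worst case.
\item All graphs are presented in the same array, and the total time is
  $O(g_n)$. All but a fraction $2^{-\Omega(n)}$ of the transitions change at
  most four edges.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $n$ is large. By Proposition~\ref{prop:batch}
and~\eqref{eq:F}, the seed search meets every seed other than $A_0$ exactly
once. By Remark~\ref{rem:canon}, the foreground therefore outputs exactly one
graph from every ordinary class. Lemma~\ref{lem:slow} covers the other
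classes. We have to check the timing.

A Gray code on $k$ bits can be initialized in time $O(k)$. Afterwards, the
position of the next bit to be flipped, or the end of the code, is found in
time $O(1)$~\cite{BER}. Adding a switch changes at most four edges. So the
foreground needs constant time per graph within a batch.

The seed search examines at most $2^{n+0.15n^2}$ pairs, each in polynomial
time. Its entire work is thus less than $2^{0.35n^2}$, which is a lower bound
on the size of a single batch. Hence, when a batch ends, the next seed is
ready, or the search has finished. The foreground takes over the seed by
exchanging a constant number of pointers.

By~\eqref{eq:M} and Theorem~\ref{thm:code}, there are at least
$g_n-2^{-n/3}M_n\ge M_n/2$ ordinary classes. So the process for the
exceptional graphs, which needs at most $2^{-n/4}M_n$ instructions, finishes
before the foreground does. It presents its graphs in a third array. This
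proves Part~1.

For Part~2, we keep one output array and apply each switch to it as well. We
rewrite it completely at the beginning of each batch, and before and after
each exceptional graph. This happens at most
$2^{n+0.15n^2}+2\cdot2^{-n/3}M_n=2^{-\Omega(n)}g_n$ times, at a cost of
$O(n^2)$ each.
\end{proof}

If every graph has to be printed in full, then Part~1 gives delay $O(n^2)$,
which is linear in the size of an adjacency matrix.

\section{Comparison with Earlier Methods}\label{sec:compare}

From~\cite{KPP} we have taken the selection of representatives by sorted
columns. Both methods derive the values that this selection forces.
There, the sorted matrix consists of the variables themselves, and the forced
values are described by a face of the cube. Here, it consists of adaptively
chosen linear forms, and they are described by an affine space over~$\F$. Our
proofs do not rely on the theorems of that paper.

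Refining a partition of the vertices is the standard way to label random
graphs canonically~\cite{BES,BK}. That counting modulo two suffices to order
the vertices of almost all graphs is known from finite model theory, see
Hella, Kolaitis, and Luosto~\cite{HKL}. These results concern the recognition
of a canonical labeling. What we need in addition is the structure of the
\emph{set} of canonical graphs, as given by Propositions~\ref{prop:index}
and~\ref{prop:batch}. Sorting vertices by their adjacency to a small tuple, as
in Lemma~\ref{lem:slow}, is also a familiar device~\cite{BES}.

The idea of letting the many easy graphs pay for the few hard ones is due to
Goldberg~\cite{Gol}. Her algorithm spends polynomial time on each easy graph.
In Algorithm~2, a single test certifies a whole batch.

Arithmetic coding along a tree of binomial splits has been used for graphs by
Choi and Szpankowski~\cite{CS}, and for multisets by Steinruecken~\cite{Ste}.
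The former scheme has expected length within $O(n)$ bits of the entropy.
Shuffle coding~\cite{KSZMT} recovers the bits spent on a labeling, but its
optimal version calls a canonical labeling algorithm. In
Proposition~\ref{prop:index}, the splits are isomorphism invariant from the
first step on, and all sorted graphs have exactly the same weight. This is
what removes the surplus. For necklaces, exact indexing in polynomial time is
possible~\cite{KKS}.

Finally, compact constraints that remove isomorphic graphs from a search are
an active topic, see~\cite{CJS}. Anders, Brenner, and Rattan~\cite{ABR} showed
that efficiently computable complete constraints would place graph isomorphism
in coNP. Our results do not meet this obstacle. The encoder need not be
canonical on exceptional graphs, and the listing algorithm can afford to treat
them slowly.

\section{Concluding Remarks}

We have shown that unlabeled graphs can be listed in constant time per graph,
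and stored with exponentially small relative waste of code words. Both results
rest on sorting vertices by parities, which makes almost all representatives
fill affine spaces. The statements are asymptotic. We have not tried to make
$n_0$ small, and we have not implemented the algorithms.

Our code is not a bijection between the classes and $\{0,\dots,g_n-1\}$. A
bijection with a polynomial time encoder would solve graph isomorphism. Even
the computation of $g_n$ in time polynomial in $n$ is an old question of
Wilf~\cite{Wilf}, on which our method says nothing.

It seems worthwhile to try parity fixing on hypergraphs and on matrices with
row and column symmetry. Graphs with a prescribed number of edges will need a
further idea, since switches do not preserve this number.

\end{document}
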